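\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\newcommand{\com}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\oh}{\mathcal{O}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eu}{\mathsf{e}}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{The exact solution of the Enriques Calabi-Yau 3-fold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\setcounter{section}{-1}
\section{Introduction}
\subsection{Overview}
Let $X$ be an Enriques surface with $K3$ cover $\pi:S\to X$, and let $E$ be an elliptic curve. The Enriques Calabi-Yau 3-fold is
$$Q=(S\times E)/\Z_2,$$
where $\Z_2$ acts by the covering involution on $S$ and by $-1$ on $E$. Modulo torsion, a curve class of $Q$ is a pair $(\beta,d)$. Here $\beta$ lies in the lattice
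$$H_2(X,\Z)'\cong U\oplus E_8(-1),$$
and $d$ is the multiplicity of $[E]$. Let $N_{g,(\beta,d)}$ be the genus $g$ Gromov-Witten invariant, summed over all integral lifts of the class. The partition function is
$$Z=\exp\Big(\sum_{g\geq0}\ \sum_{(\beta,d)\neq0}N_{g,(\beta,d)}\,u^{2g-2}v^\beta q^d\Big).$$

Maulik and Pandharipande \cite{mp} studied the terms of genus $g\leq2$. Their main result is the formula, for $d>0$,
\begin{equation}\label{mp2}
N_{2,(\beta,d)}=\sigma_1(d)\Big(N_{1,(\beta,0)}\langle\beta,\beta\rangle+\!\!\sum_{\beta_1+\beta_2=\beta}\!\!N_{1,(\beta_1,0)}N_{1,(\beta_2,0)}\langle\beta_1,\beta_2\rangle\Big).
\end{equation}
They predicted that an exact solution exists in all genera. We find such a solution. Theorem \ref{main} is a closed formula for $Z$, in every genus and every curve class, as a sum of residues on families of hyperelliptic curves.

\subsection{Earlier calculations}
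For the fiber classes $d=0$, a formula in all genera was predicted by Klemm and Mari\~no \cite{km} and proven by Oberdieck \cite{ob}. For $d>0$, Grimm, Klemm, Mari\~no, and Weiss \cite{gkmw} obtained predictions up to genus 6 from the holomorphic anomaly equation. Their boundary conditions do not fix the holomorphic ambiguity in all genera. The automorphic aspects of the theory are discussed by Oberdieck and Williams \cite{ow}.

An explicit evaluation of the whole series $Z$ is asked for in \cite{ob}. We know of no earlier conjecture for the answer.

\subsection{Spectral curves}\label{spec}
Let $C_q=\com/(2\pi\ii\,\Z+\Z\log q)$, with coordinate $w$. Set
$$\Theta(w)=(e^{w/2}-e^{-w/2})\prod_{n\geq1}\frac{(1-q^ne^w)(1-q^ne^{-w})}{(1-q^n)^2},\qquad\zeta=\frac{\Theta'}{\Theta}.$$
The function $\mathsf x=-\zeta'$ differs from the Weierstrass function $\wp$ by a constant.

Let $J\subset\Z_{>0}\times C_q[2]$ be a finite set, and let $u\neq0$ be small. For each $j=(r_j,e_j)\in J$, identify the two points
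\begin{equation}\label{nodes}
w_j^\pm=e_j\pm\frac{\ii\,r_ju}{2}
\end{equation}
of $C_q$. The result is a nodal curve $y^2=f_0(x)$, where $x=\mathsf x(w)$ and $f_0$ is monic of degree $2|J|+3$.

For a monic polynomial $f$ near $f_0$, let $\Sigma$ be the curve $y^2=f(x)$. We mark $\Sigma$ as follows. The cycles $A_0,B_0$ come from cycles on $C_q$ which have periods $2\pi\ii,\log q$ and stay away from $C_q[2]$. The cycle $A_j$ is a small loop around $w_j^+$. The cycle $B_j$ follows a short path from $w_j^-$ to $w_j^+$ and closes through the $j^{th}$ neck. For $j,l\in\{0\}\cup J$, define holomorphic differentials $\omega_l$ and multiplicative periods $k_{jl}$ by
$$\oint_{A_j}\omega_l=2\pi\ii\,\delta_{jl},\qquad k_{jl}=\exp\oint_{B_j}\omega_l.$$

Let $\mathcal H_J$ be the germ at $f_0$ defined by fixing the first row of the period matrix,
\begin{equation}\label{row}
k_{00}=q,\qquad k_{0j}=e^{\ii r_ju},
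\end{equation}
and by normalizing the affine coordinate $x$,
\begin{equation}\label{gauge}
\oint_{A_0}x\,\omega_0=0,\qquad x\cdot\Big(\int_\infty\omega_0\Big)^2\to1\ \text{ at }\infty.
\end{equation}
By Lemma \ref{coord} below, the periods
$$a_j=\frac1{2\pi\ii}\oint_{A_j}x\,\omega_0,\qquad j\in J,$$
are coordinates on $\mathcal H_J$. Write $\omega_0=P(x)\,dx/y$, and let
\begin{equation}\label{Delta}
\Delta=\text{const}\cdot\disc(f)\cdot\prod_{f(x)=0}P(x)\cdot\det\Big(\oint_{A_j}\frac{x^ndx}{y}\Big)^{12},
\end{equation}
where $j\in\{0\}\cup J$ and $0\leq n\leq|J|$. The constant and the square root are chosen so that
$$\sqrt\Delta=\big(1+O(a)\big)\prod_{j\in J}a_j.$$

\subsection{The formula}
Let $\mathcal P\subset H_2(X,\Z)'$ be the set of classes of nonnegative square and positive degree. Let $(q)_\infty=\prod_{n\geq1}(1-q^n)$.

\begin{Theorem}\label{main}
The partition function of the Enriques Calabi-Yau 3-fold is
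$$Z=\frac1{(q)_\infty^{12}}\sum_J2^{|J|}\sum_{(\beta_j)\in\mathcal P^J}v^{\sum r_j\beta_j}\ \Res_{a=0}\ \prod_{j,l\in J}k_{jl}^{-\frac12\langle\beta_j,\beta_l\rangle}\ \frac{\prod_{j\in J}da_j}{\sqrt\Delta},$$
where $J$ runs over the finite subsets of $\Z_{>0}\times C_q[2]$.
\end{Theorem}

The empty set contributes 1 to the sum. Since the lattice is even and $k_{jl}=k_{lj}$, only integral powers of the periods occur. The coefficient of each $v^\beta$ is a {\em finite} sum which computes all $g$ and all $d$ at once. We will see that each residue has a Laurent expansion in $q^{1/2}$ with coefficients rational in $e^{\ii u/2}$. The equality holds after these coefficients are expanded in $u$. An example is worked out in Section \ref{ex}.

\subsection{Method}
In Section \ref{one}, the residues are identified with invariants of a formal Gaussian integral. We use the loop equations of matrix models \cite{beo,eo}. The form of the genus 1 term, and its symmetry in the two coordinates of the spectral curve, go back to \cite{ch,ekk}. Our curves do not fit these references exactly, so we give proofs.

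In Section \ref{two}, we write $Z$ as an integral over a product of two Hilbert schemes of curves on a $\proj^1$-bundle over $X$. The gluing is done by Markman's expression \cite{ma} for the diagonal of $S^{[k]}$, in the form of \cite{co}. Localization then leads to the nested Hilbert schemes of \cite{gsy,gt}. We pass from $X$ to $\com^2$ by universality, as in \cite{gny,la}.

In Section \ref{three}, the series on $\com^2$ is evaluated by the free fermion methods of \cite{co,no}. The appearance of a matrix integral at integral values of the parameters is an idea familiar from gauge theory \cite{dv}. Neither the fiber class formula nor the holomorphic anomaly equation is used.

\section{Gaussian integrals}\label{one}
\subsection{Genus expansions}
Let $J$ be a finite set, and let $G$ be the Barnes function, so $G(n+1)=\prod_{k=0}^{n-1}k!$. We consider functions of $N\in\Z_{\geq0}^J$ and a parameter $\hbar\to0$. A factor
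$$\exp\Big(c\hbar^{-2}+\sum_jN_jc_j(\hbar)\Big)$$
is {\em negligible} if each $c_j(\hbar)$ is a linear combination of $\hbar^{-1}\log\hbar$, $\hbar^{-1}$, $\log\hbar$, and $1$. A function has a {\em genus expansion} if, up to a negligible factor, it is asymptotic for each $N$ to
\begin{equation}\label{genus}
\prod_jG(N_j+1)(\hbar\kappa_{jj})^{\binom{N_j}2}\prod_{j<l}\kappa_{jl}^{N_jN_l}\cdot\exp\sum_{g\geq0}\hbar^{2g-2}F_g(\hbar N).
\end{equation}
Here $\kappa_{jl}=\kappa_{lj}\neq0$, the $F_g(a)$ are formal power series, and $F_0=O(a^3)$.

The function determines the data
$$\mathsf k_{jl}=\kappa_{jl}\,a_j^{\delta_{jl}}\exp\Big(\frac{\partial^2F_0}{\partial a_j\partial a_l}\Big),\qquad e^{F_1}.$$
Indeed, second differences of the logarithm in $N$ give the $\kappa_{jl}$. The terms of positive order in $\hbar$ are polynomials in $N$ and give $F_0$ and $F_1-F_1(0)$. The case $N=0$ gives $e^{F_1(0)}$. For $(\beta_j)\in\mathcal P^J$, the {\em residue} of the expansion is
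\begin{equation}\label{R}
\Res_{a=0}\ \prod_{j,l}\mathsf k_{jl}^{-\frac12\langle\beta_j,\beta_l\rangle}\ e^{12F_1}\prod_j\frac{da_j}{a_j}.
\end{equation}

\subsection{The integral}\label{integral}
Let $x_0$ be a meromorphic function on $C_q$. Let $w_j^\pm\in\com$ be points whose images in $C_q$ are distinct and are not poles of $x_0$. Assume
$$c_j=x_0'(w_j^+)-x_0'(w_j^-)\neq0.$$
Define $W_j(s)=\frac12c_js^2+\cdots$ and $K_{jl}(s)$ by
$$W_j''(s)=x_0'(w_j^++s)-x_0'(w_j^-+s),$$
$$K_{jl}(s)=\frac{\Theta(w_j^+-w_l^++s)\,\Theta(w_j^--w_l^-+s)}{\Theta(w_j^+-w_l^-+s)\,\Theta(w_j^--w_l^++s)}.$$
Take variables $s_\alpha$, of which $N_j$ have type $j(\alpha)=j$. Let
$$\mathcal M=\frac1{\prod N_j!}\int\Xi\ \prod_\alpha ds_\alpha,\qquad\Xi=\prod_\alpha e^{W_{j(\alpha)}(s_\alpha)/\hbar}\prod_{\alpha<\gamma}K_{j(\alpha)j(\gamma)}(s_\alpha-s_\gamma),$$
expanded as a formal Gaussian integral at $s=0$.

We have
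$$K_{jj}(s)=-\Theta(w_j^+-w_j^-)^{-2}s^2\big(1+O(s^2)\big).$$
Hence $\mathcal M$ is a Gaussian integral over Hermitian matrices of sizes $N_j$, perturbed by single traces of order $\hbar^{-1}$ and double traces of order $\hbar^0$. By the ribbon graph expansion, $\mathcal M$ has a genus expansion with $F_1(0)=0$ and
\begin{equation}\label{kappa}
\kappa_{jj}=\frac1{c_j\,\Theta(w_j^+-w_j^-)^2},\qquad\kappa_{jl}=K_{jl}(0)\quad(j\neq l).
\end{equation}
Let $\mathsf R(x_0,w^\pm_\bullet;\beta_\bullet)$ be its residue \eqref{R}. Two properties follow from the definition.
\begin{enumerate}
\item[(a)] $\mathsf R$ is a polynomial in $c_j^{-1}$, $\kappa_{jl}^{-1}$, and the Taylor coefficients of $W_j$ and of $K_{jl}$ divided by its leading term.
\item[(b)] Replacing $x_0$ by $tx_0$ replaces $a$ by $a/t$ in $\mathsf k_{jl}$ and $F_1$. So $\mathsf R$ does not change.
\end{enumerate}

For the rest of Section \ref{one}, the points $w_j^\pm$ are given by \eqref{nodes}. Our goal is the following evaluation.

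\begin{Proposition}\label{solve}
For $x_0=\mathsf x$, we have $\mathsf k_{jl}=k_{jl}$ and $e^{12F_1}=\prod_ja_j/\sqrt\Delta$. Hence $\mathsf R(\mathsf x,w^\pm_\bullet;\beta_\bullet)$ is the residue in Theorem \ref{main}.
\end{Proposition}

\subsection{The family $\mathcal H_J$}
\begin{Lemma}\label{coord}
The germ $\mathcal H_J$ is nonsingular with coordinates $a_j$. The functions $\Delta/\prod a_j^2$ and $k_{jl}/a_j^{\delta_{jl}}$ are holomorphic units. At $a=0$, the latter take the values \eqref{kappa} for $x_0=\mathsf x$.
\end{Lemma}

\begin{proof}
We use the classical description of a nodal degeneration \cite[Chapter III]{fay}. The $\omega_l$ and $k_{jl}$ are holomorphic in $f$. At $f_0$,
$$\omega_0=dw,\qquad\omega_j=d\log\frac{\Theta(w-w_j^+)}{\Theta(w-w_j^-)}.$$
Write the $j^{th}$ neck as $s_+s_-=\varepsilon_j$, where $s_\pm$ restricts to $w-w_j^\pm$ on the corresponding branch at $f_0$. Integrating $\omega_l$ gives $k_{jl}=K_{jl}(0)$ at $f_0$ for $j\neq l$. Likewise, $k_{jj}/\varepsilon_j$ is a unit with value $-\Theta(w_j^+-w_j^-)^{-2}$.

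The locus where all $\varepsilon_j$ vanish is parameterized by the modulus of the normalization, the positions of the nodes, and the affine changes of $x$. The left sides of \eqref{row} and \eqref{gauge} are coordinates on it. So the $\varepsilon_j$ are coordinates on $\mathcal H_J$.

Since $\oint_{A_j}\omega_0=0$, we have on the neck, to leading order,
$$\omega_0=(s_+-s_-)\frac{ds_+}{s_+},\qquad x=\text{const}+\frac{c_j}2(s_+-s_-).$$
Hence $a_j/\varepsilon_j$ is a unit with value $-c_j$. The two roots of $f$ in the neck lie at $s_+\sim-s_-\sim\pm\sqrt{-\varepsilon_j}$. The form $dx/y$ is a unit multiple of $ds_+/s_+$. So the product of the values of $P$ at these roots is a unit times $\varepsilon_j$. Finally, $\disc(f)$ is a unit times $\prod\varepsilon_j$, and the other factors of \eqref{Delta} are units.
\end{proof}

We enlarge the family by rescaling $x$ to $tx$. The enlarged family has coordinates $(a,t)$, and we compare it with $\mathcal M$ for $x_0=t\mathsf x$.

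Let $C^\circ\subset C_q$ be the complement of small disks about the $w_j^\pm$. By \eqref{row}, the function $w=\int_\infty\omega_0$ identifies the complement of the necks in $\Sigma$ with $C^\circ$. Again by \eqref{row}, the coordinates $s=w-w_j^\pm$ at the two ends of the $j^{th}$ neck extend to a single function. It presents the neck as a double cover of a disk. Let $\rho\mapsto\bar\rho$ be the covering involution. For $a_j\neq0$, its two fixed points are the zeros of $\omega_0$ in the neck.

Let $\mathsf B$ be the fundamental bidifferential of $\Sigma$ with vanishing $A$-periods. It satisfies $\oint_{B_l}\mathsf B=\omega_l$. Derivatives of $x$ taken at fixed $w$ have at most simple poles at the zeros of $\omega_0$. Comparing $A$-periods and poles at $\infty$, we find
\begin{equation}\label{vary}
\frac{\partial x}{\partial a_j}\,dw=\omega_j,\qquad\frac{\partial x}{\partial t}\,dw=\nu,\qquad\text{where }\ \nu=\frac{\mathsf B(\,\cdot\,,w')}{dw'}\Big|_{w'=0}.
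\end{equation}

\subsection{Loop equations}
For $w\in C^\circ$, let
$$\phi(w)=x_0(w)+\hbar\sum_\alpha\Big(\zeta(w-w_{j(\alpha)}^+-s_\alpha)-\zeta(w-w_{j(\alpha)}^--s_\alpha)\Big).$$
With $a=\hbar N$, the mean and the covariance of $\phi$ in $\mathcal M$ are
$$\phi_0(w)+\hbar^2\phi_1(w)+\cdots,\qquad\hbar^2\Psi(w,w')+\cdots,$$
where $\phi_0,\phi_1,\Psi$ are power series in $a$. The periods of $\phi\,dw$ along $A_0$ and $A_j$ are $0$ and $2\pi\ii a_j$.

Fix $j$. For a function $g$ on $C^\circ$, write
$$g_\pm(s)=g(w_j^\pm+s),\qquad[g]=g_+-g_-.$$
Let $\equiv$ denote equality, in each degree in $a$, modulo functions which extend holomorphically over the $s$-disk. Clearly $\phi_++\phi_-\equiv0$. For $j(\alpha)=j$,
$$[\phi]=\frac{2\hbar}{s-s_\alpha}+\hbar\frac{\partial\log\Xi}{\partial s_\alpha}+O(s-s_\alpha).$$
The polar part of $[\phi]^2\,\Xi$ at $s_\alpha$ is therefore the total derivative $4\hbar^2\partial_{s_\alpha}\big(\Xi/(s-s_\alpha)\big)$. So the mean of $[\phi]^2$ is $\equiv0$. The same argument applies, to first order in $\epsilon$, to the integrand $\Xi\cdot(1+\epsilon\hbar^{-2}\phi(w'))$ and the function $\phi-\epsilon\zeta'(\,\cdot-w')$. We obtain
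\begin{equation}\label{loop}
\begin{gathered}
{}[\phi_0]^2\equiv0,\qquad[\phi_0]\,\big[\Psi(\,\cdot\,,w')-\zeta'(\,\cdot-w')\big]\equiv0,\\
[\phi_0]\,[\phi_1]\equiv2\Psi(w_j^++s,w_j^-+s).
\end{gathered}
\end{equation}
The last equation also uses that the variance of $\phi_++\phi_-$ is $\equiv0$.

On each neck, let
$$\Pi(\rho)=\frac{\mathsf B(\rho,\bar\rho)}{(x(\rho)-x(\bar\rho))\,dw}.$$
The function $[x]^2$ has exactly two zeros in the disk, so $\Pi$ has poles only at the zeros of $\omega_0$. It is odd under $\rho\mapsto\bar\rho$ and so has no residues. Let $\Omega$ be the differential on $\Sigma$ with the principal parts of $\Pi$ and with vanishing $A$-periods. On $C^\circ$, the form $2\pi\ii\,\Omega$ is the integral of $\Pi(\rho)\int^\rho\mathsf B$ over the boundaries of the necks. Hence it is holomorphic in $a$.

\begin{Lemma}\label{match}
On $C^\circ$, we have
$$\phi_0=x,\qquad\big(\Psi(w,w')-\zeta'(w-w')\big)\,dw\,dw'=\mathsf B,\qquad\phi_1\,dw=\Omega.$$
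\end{Lemma}

\begin{proof}
A holomorphic function on a neck which is invariant under $\rho\mapsto\bar\rho$ is holomorphic in $s$. So the right sides satisfy \eqref{loop}. In each of the three cases in turn, the difference $g$ of the two sides is holomorphic on $C^\circ$, has vanishing $A$-periods, and satisfies
$$g_++g_-\equiv0,\qquad\big([x_0]+O(a)\big)[g]\equiv0$$
for every $j$. The function $[x_0]$ has a simple zero at $s=0$. So a coefficient of $g$ of lowest degree in $a$ extends to $C_q$ with at most simple poles at the $w_j^\pm$. Its residues and its $A_0$-period vanish, so it is zero.
\end{proof}

The potentials $W_j$ are linear in $t$. Hence $\hbar^2\partial_t\log\mathcal M$ is the mean of $(\phi-x_0)(0)$, up to a linear function of $a$. By Lemma \ref{match},
\begin{equation}\label{dt}
\frac{\partial\log\mathsf k_{jl}}{\partial t}=\frac{\partial^2x}{\partial a_j\partial a_l}\Big|_{w=0},\qquad\frac{\partial F_1}{\partial t}=\frac\Omega{dw}\Big|_{w=0}.
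\end{equation}

\subsection{Proof of Proposition \ref{solve}}
\subsubsection{Genus 0}
By \eqref{vary} and \eqref{dt},
$$\partial_t\log k_{jl}=\partial_t\partial_{a_j}\oint_{B_l}x\,dw=\partial_{a_j}\oint_{B_l}\nu=\partial_{a_j}\frac{\omega_l}{dw}\Big|_{w=0}=\partial_t\log\mathsf k_{jl}.$$
The ratio $k_{jl}/\mathsf k_{jl}$ is thus a power series in $a/t$ which is independent of $t$. It equals 1 by Lemma \ref{coord}.

\subsubsection{Genus 1}
For a local coordinate $\xi$ on $\Sigma$, let $b_\xi$ be the restriction to the diagonal of $\mathsf B/d\xi\,d\xi'-(\xi-\xi')^{-2}$. With primes denoting $d/dw$, define a meromorphic function on $\Sigma$ by
$$h=\frac1{x'}\Big(\frac{b_w}2-\frac{(\log x')''}{24}\Big).$$
The Schwarzian rule $b_w=b_xx'^2+\frac16\{x,w\}$ gives
$$h=\frac{b_xx'}2+\frac{(\log x')''-((\log x')')^2}{24x'}.$$
The right side is the definition of $h$ with $x$ and $w$ exchanged.

At a zero of $dw$, write $w=w_*+\xi^2$, $x=x_*+\sum_{n\geq1}x_n\xi^n$, and $b=b_\xi(0)$. Then $b_w=\frac1{16}\xi^{-4}+\frac14b_\xi\,\xi^{-2}$. A direct expansion yields
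\begin{equation}\label{hpole}
h=\frac1{48x_1\xi^3}+\frac1{4x_1\xi}\Big(b-\frac{x_3}{4x_1}\Big)+O(1),
\end{equation}
$$\Pi=-\frac1{4x_1\xi^2}\Big(\frac1{4\xi^2}+b-\frac{x_3}{4x_1}\Big)d\xi+O(1)\,d\xi.$$
So $\Omega$ and $dh$ have the same principal parts there. By \eqref{dt} and the residue theorem,
\begin{equation}\label{swap}
\partial_tF_1=-\sum_{dw=0}\Res h\nu=\sum_{dx=0}\Res h\nu+\frac1{16t}.
\end{equation}
The last term is the residue at $\infty$, where $h\sim w/16t$.

At a root $x_*$ of $f$, write $x=x_*+\xi^2$, $w=w_*+w_1\xi+w_3\xi^3+\cdots$, and $b=b_\xi(0)$. The number $2w_*$ is a period of $\omega_0$ and so is constant. With dots denoting $\partial_t$,
$$\nu=-\dot w|_x\,dx=\big(w_1\dot x_*+(3w_3\dot x_*-2\dot w_1)\xi^2+\cdots\big)d\xi.$$
By the symmetry of $h$, formula \eqref{hpole} holds with $w_n$ in place of $x_n$. Therefore
\begin{equation}\label{local}
\Res_{\xi=0}h\nu=-\frac{\dot w_1}{24w_1}+\frac b4\,\dot x_*,\qquad w_1=\frac{2P(x_*)}{\sqrt{f'(x_*)}}.
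\end{equation}

Let $\mathsf d$ be the determinant in \eqref{Delta}. We recall the proof of the classical identity
\begin{equation}\label{tau}
\frac\partial{\partial x_*}\log\big(\mathsf d\cdot\disc(f)^{1/8}\big)=-\frac b2.
\end{equation}
Let $\eta_n=(x-x_*)^ndx/y$. Differentiating $1/y$ in $x_*$ sends $\eta_n$ to $\frac12\eta_{n-1}$. So $\partial\log\mathsf d/\partial x_*$ is the coefficient of $\eta_0$ in the holomorphic differential with the same $A$-periods as $\frac12\eta_{-1}$. Write $\eta_0=c(1+c'\xi^2+\cdots)d\xi$. That differential is $\frac12\eta_{-1}-\frac c2\,\mathsf B(\,\cdot\,,\xi')/d\xi'|_{\xi'=0}$, and the coefficient is $\frac12(c'-b)$. Since $c'=-\frac14\,\partial\log\disc(f)/\partial x_*$, we obtain \eqref{tau}.

Equations \eqref{swap}--\eqref{tau} give
$$t\,\partial_t\Big(F_1+\frac1{24}\log\frac\Delta{\prod a_j^2}\Big)=\frac1{16}.$$
Both $F_1$ and $\Delta$ are homogeneous in $(a,t)$. So the operator $\sum a_j\partial_{a_j}$ takes the power series in parentheses to a constant, which must be 0. The series is thus independent of $a$. It vanishes at $a=0$, $t=1$. Proposition \ref{solve} is proven. \qed

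\section{Ideal sheaves}\label{two}
\subsection{Tools}
Cohomology is taken with $\Q$-coefficients. By deformation invariance, we may assume $X$ contains no smooth rational curve. The nonzero effective classes are then exactly the elements of $\mathcal P$.

For families of sheaves $F,F'$ on a surface $Y$, let $\chi(F,F')$ be the $K$-theory class of $R\mathrm{Hom}$ along $Y$, and let $\chi(F)=\chi(\oh,F)$. On $Y^{[k]}\times Y^{[k']}$, the class
$$\mathsf E_L=\chi(L)-\chi(I,I'\otimes L)$$
has rank $k+k'$. Its Euler class is $\eu(\mathsf E_L)=c_{k+k'}(\mathsf E_L)$. Let $I_n(\,\cdot\,,\cdot\,)$ denote the Hilbert scheme of curves on a 3-fold with holomorphic Euler characteristic $n$.

Besides virtual localization \cite{gp} and the degeneration formula for descendents of ideal sheaves \cite{lw}, we use three results.

\begin{enumerate}
\item[(i)] The GW/DT correspondence \cite{mnop} holds for $Q$ by \cite{pa,pp} and \cite{br}. The degree 0 series is 1 by \cite{bf}, since $Q$ has Euler characteristic 0. Thus
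$$Z=\sum(-p)^nv^\beta q^d\,\deg\,[I_n(Q,(\beta,d))]^{vir},\qquad p=e^{-\ii u},$$
and the coefficient of each $v^\beta q^d$ is rational in $p$.

\item[(ii)] If $K_Y$ is torsion, then $\eu(\mathsf E_\oh)$ is the class of the diagonal for $k=k'$ and vanishes otherwise \cite[Theorem 1]{co}.

\item[(iii)] Consider the nested Hilbert scheme of chains of ideals
$$I_0\subset\cdots\subset I_\ell\subset\oh_Y,\qquad I_r=I_{Z_r}(-C_{r+1}-\cdots-C_\ell),$$
with $Z_r\in Y^{[d_r]}$ and $C_r$ in a linear system $|L_r|$, where $H^1(\oh_Y)=0$. It has a perfect obstruction theory with virtual tangent class
$$\chi(\oh)-\sum_{r=0}^\ell\chi(I_r,I_r)+\sum_{r=1}^\ell\chi(I_{r-1},I_r).$$
The virtual class pushes forward to
$$\prod_{r=1}^\ell\eu(\mathsf E_{\mathcal L_r})\cap\Big(\prod_r[Y^{[d_r]}]\times\prod_r[\,|L_r|\,]^{vir}\Big),$$
where $\mathcal L_r=L_r\boxtimes\oh(1)$ and $\mathsf E_{\mathcal L_r}$ is formed from $Z_{r-1},Z_r$. See \cite{gsy} and \cite[Theorem 5.6]{gt}.
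\end{enumerate}

On $S$, the class $[\,|L|\,]^{vir}$ vanishes for $L\neq\oh$, see \cite{gt}. On $X$, each $\beta\in\mathcal P$ is the class of two line bundles $L$. Both have $H^2(L)=0$ and $\chi(L)=1+\frac12\langle\beta,\beta\rangle>0$. The obstruction bundle of $|L|$ is $H^1(L)\otimes\oh(1)$. With $a$ the hyperplane class,
\begin{equation}\label{sw}
\int_{[\,|L|\,]^{vir}}g(a)=\Res_{a=0}\frac{g(a)\,da}{a^{1+\frac12\langle\beta,\beta\rangle}}.
\end{equation}

\subsection{Fixed loci}\label{fixed}
Let $Y$ be $X$ or $S$. The torus $\com^*$ acts on $\proj(\oh\oplus K_Y)$ and fixes two sections. Near a section, a fixed ideal sheaf $\mathcal I$ is a graded ideal, given by a chain $I_0\subset I_1\subset\cdots$ on $Y$. The two chains stabilize to the same ideal $I\in Y^{[d]}$. So the fixed locus is a union of fiber products of two nested Hilbert schemes over $Y^{[d]}$.

Let $z$ be the conormal weight of a section. Set $D_0=I_0$ and $D_r=I_r-I_{r-1}$. Up to twists by the torsion bundle $K_Y$, the restriction of $\mathcal I$ to the section in $K$-theory is
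$$\mathsf S=\sum_re^{rz}D_r.$$
By localization along the ruling, the virtual tangent class is given by
\begin{equation}\label{Tvir}
-T^{vir}=\chi(I,I)-\chi(\oh)+\sum_{\text{sections}}\ \sum_{r,r'}\frac{e^{(r'-r)z}-1}{1-e^z}\,\chi(D_r,D_{r'}).
\end{equation}
The weight 0 part of the inner sum is
$$-\sum_{r<r'}\chi(D_r,D_{r'})=\sum_{r\geq1}\big(\chi(I_{r-1},I_{r-1})-\chi(I_{r-1},I_r)\big).$$
Hence the fixed part of $T^{vir}$ is the sum of the two classes of (iii) minus $T_{Y^{[d]}}$. A virtual class depends only on the scheme and the virtual tangent class \cite[Theorem 4.6]{si}. The virtual class of the fixed locus is therefore the Gysin pull-back, along the diagonal of $Y^{[d]}$, of the product of the two classes of (iii).

By (ii), a step of a chain with $L_r=\oh$ contributes only if $I_{r-1}=I_r$. For $Y=S$, all steps are of this kind. We conclude the following.

\begin{Lemma}\label{k3}
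The descendent integrals over the Hilbert schemes of curves on $S\times\proj^1$ vanish, except over $I_k(S\times\proj^1,k[\proj^1])=S^{[k]}$.
\end{Lemma}

\subsection{Degeneration}
Let
$$R=(S\times\proj^1)/\Z_2=\proj(\oh\oplus K_X).$$
It contains $S$ as an anticanonical bisection with trivial normal bundle. We write curve classes of $R$ as $(\beta,d)$, where $d$ is the multiplicity of the ruling. The virtual dimension is $2d$.

Take two copies of $R$. Label the fixed sections of the first by $1,4$ and those of the second by $2,3$. Let $\com^*$ act with conormal weights
\begin{equation}\label{weights}
(z_1,z_2,z_3,z_4)=(z,-z,z,-z).
\end{equation}
Let $\mathsf S^i$ be the restriction of the universal ideal sheaf to the $i^{th}$ section. On
$$\mathbf I=I_n(R,(\beta,d))\times I_{n'}(R,(\beta',d')),$$
the equivariant class
$$\mathsf F=2\chi(\oh_X)-\chi(\mathsf S^1,\mathsf S^2)-\chi(\mathsf S^4,\mathsf S^3)$$
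has rank $2d+2d'$. For an extra parameter $m$, let
$$\eu(e^m\mathsf F)=\sum_{k\geq0}m^{2d+2d'-k}c_k(\mathsf F).$$
Define
$$Z(z)=\sum(-\Lambda)^d(-\Lambda')^{d'}(-p)^{n+n'-d-d'}v^{\beta+\beta'}\int_{[\mathbf I]^{vir}}\eu(e^m\mathsf F).$$
Each integral is a power series in $z/m$. By localization, it is rational.

\begin{Proposition}\label{glue}
With $q=\Lambda\Lambda'$, we have $Z(0)=Z$.
\end{Proposition}

\begin{proof}
A {\em descendent} $\tau$ is a polynomial in the K\"unneth components, along $S$, of the Chern character of the universal ideal sheaf. It defines a class on $S^{[k]}$, and these classes span $H^*(S^{[k]})$ by \cite{lqw}. It also defines a class on the Hilbert schemes of any 3-fold with a marked copy of $S$.

Let $\epsilon$ be the boundary map to $S^{[2d]}$ from a relative Hilbert scheme. Over the ring $\Q((p))[[v]]$, set
\begin{align*}
\mathsf L_d&=\sum(-p)^{n-d}v^\beta\,\epsilon_*[I_n(R/S,(\beta,d))]^{vir},\\
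\mathsf A(\tau)&=\sum(-p)^{n-2d}v^{\pi_*\tilde\beta}\,\epsilon_*\big(\tau\cap[I_n(S\times\proj^1/S_\infty,(\tilde\beta,2d))]^{vir}\big),\\
\langle\tau\rangle_d&=\sum(-p)^{n-d}v^\beta\int_{[I_n(R,(\beta,d))]^{vir}}\tau.
\end{align*}
In the second line, $\tau$ is placed on the fiber $S_0$.

We apply the degeneration formula three times: to the degeneration of $Q$ to $R\cup_SR$ of \cite[Section 1.4]{mp}, to the normal cone of $S\subset R$, and to the normal cone of a fiber of $S\times\proj^1$. Using Lemma \ref{k3} in the last case, we find
$$Z=\sum_dq^d\int\mathsf L_d^2,\qquad\langle\tau\rangle_d=\int\mathsf L_d\,\mathsf A(\tau),\qquad\int\tau\tau'=\int\mathsf A(\tau)\mathsf A(\tau').$$
All the integrals are over $S^{[2d]}$.

By the third equation, $\mathsf A$ takes descendents representing a basis of $H^*(S^{[2d]})$ to a basis. By the same equation, $\mathsf A$ then descends to an isometry of $H^*(S^{[2d]})$. So $\widetilde{\mathsf L}_d=\mathsf A^{-1}\mathsf L_d$ satisfies
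$$\langle\tau\rangle_d=\int\widetilde{\mathsf L}_d\,\tau,\qquad Z=\sum_dq^d\int\widetilde{\mathsf L}_d^2.$$

We have $H^*(R)=H^*(X)\otimes H^*(\proj^1)$. Hence a class on $R$ has the same restriction to both sections, and its restriction to $S$ is the pull-back of that class by $\pi$. By Grothendieck-Riemann-Roch, the nonequivariant class $c_{2d+2d'}(\mathsf F)$ is therefore the same polynomial in descendents as $\eu(\mathsf E_\oh)$ on $S^{[2d]}\times S^{[2d']}$. Thus
$$Z(0)=\sum_{d,d'}(-\Lambda)^d(-\Lambda')^{d'}\int(\widetilde{\mathsf L}_d\boxtimes\widetilde{\mathsf L}_{d'})\,\eu(\mathsf E_\oh),$$
and the result follows from (ii).
\end{proof}

\subsection{Localization}
Fix a class $\beta$, and let $Z_\beta(z)$ be the coefficient of $v^\beta$ in $Z(z)$. Choose $\ell$ larger than the degree of $\beta$ with respect to an ample line bundle. By Section \ref{fixed}, we need only consider four chains
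$$I_0^i\subset\cdots\subset I_\ell^i,\qquad I_\ell^1=I_\ell^4=I,\quad I_\ell^2=I_\ell^3=I'.$$
Their steps are indexed by $j=(r,i)$ with $1\leq r\leq\ell$. Write $r_j=r$. Let $J$ be the set of steps with nonzero curve class $\beta_j\in\mathcal P$. Then $\beta=\sum r_j\beta_j$. We have $c_1(\mathcal L_j)=\beta_j+a_j$, where $\beta_j$ and $a_j$ are 0 for $j\notin J$. Let $d_r^i$ be the length of $Z_r^i$, and let
$$\gamma_r^i=\sum_{r'>r}\beta_{(r',i)},\qquad\chi_r^i=\chi(\oh/I_r^i)=d_r^i-\tfrac12\langle\gamma_r^i,\gamma_r^i\rangle.$$
The exponent of $-p$ in $Z(z)$ is $\sum_{i,r}(\chi_r^i-\chi_\ell^i)$.

The terms of \eqref{Tvir} with $r>r'$ have nonzero weights. We replace them by their duals. By Serre duality, the inner sum of \eqref{Tvir} becomes
$$\sum_{r<r'}(e^{(r'-r)z}-1)\,\chi(D_r,D_{r'}).$$
The Euler class changes by a sign. Riemann-Roch gives $\rk\chi(I_r,I_{r'})=1-\chi_r-\chi_{r'}-\langle\gamma_r,\gamma_{r'}\rangle$. So the exponent of the sign, for one chain, is
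$$\sum_{r<r'}(r'-r)\rk\chi(D_r,D_{r'})=\sum_r(\chi_r-\chi_\ell)+\sum_r\langle\gamma_r,\gamma_r\rangle.$$
Since the lattice is even, the sign exactly turns $-p$ into $p$.

The integrand is now governed by the class
\begin{multline*}
\mathsf W=\chi(I,I)+\chi(I',I')-2\chi(\oh)+e^m\mathsf F\\+\sum_{i=1}^4\sum_{r<r'}(e^{(r'-r)z_i}-1)\,\chi(D_r^i,D_{r'}^i).
\end{multline*}
We treat $z_1,\dots,z_4$ as independent variables until Section \ref{end}.

Let $\mathsf W_\emptyset$ be the same expression with all $Z_r^i$ empty. It has the form
$$\mathsf W_\emptyset=\sum_{j\in J}\big(\chi(\oh)-\chi(\mathcal L_j)\big)+\sum_\mu n_\mu\,e^{\mu(0)}\chi\Big(\bigotimes_j\mathcal L_j^{\mu_j}\Big),$$
with integers $n_\mu$ and affine functions $\mu(a)=\mu(0)+\sum\mu_ja_j$ satisfying $\mu(0)\neq0$.

Let $\mathbf H$ be the product of the Hilbert schemes of points parameterizing the $Z_r^i$, with one factor each for $I$ and $I'$. The class $\mathsf W-\mathsf W_\emptyset+T_{\mathbf H}$ is a combination of classes $\mathsf E_L$. Its weight 0 part is the sum of the $\mathsf E_{\mathcal L_j}$ over all steps. We define its Euler class as the product of the $\eu(\mathsf E_{\mathcal L_j})$ and the Euler class of the moving part. Let
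$$\mathsf Z(X)=\sum_{(d_r^i)}(-\Lambda)^d(-\Lambda')^{d'}p^{\sum(d_r^i-d_\ell^i)}\int_{\mathbf H}\eu(\mathsf W-\mathsf W_\emptyset+T_{\mathbf H}).$$
It is a power series with constant term 1 in the three variables
\begin{equation}\label{vars}
p,\qquad p^{-2\ell}\Lambda,\qquad p^{-2\ell}\Lambda'.
\end{equation}
By virtual localization, (iii), and \eqref{sw},
\begin{equation}\label{loc}
Z_\beta(z)=\sum_{J,\,\beta_\bullet}2^{|J|}\,\mathsf C(J,\beta_\bullet),
\end{equation}
where
\begin{multline}\label{cont}
\mathsf C(J,\beta_\bullet)=p^{-\frac12\sum\langle\gamma_r^i,\gamma_r^i\rangle}\\
\times\Res_{a=0}\ \mathsf Z(X)\prod_\mu\mu(a)^{n_\mu\left(1+\frac12\sum\mu_j\mu_l\langle\beta_j,\beta_l\rangle\right)}\prod_{j\in J}\frac{da_j}{a_j^{1+\frac12\langle\beta_j,\beta_j\rangle}}.
\end{multline}

\subsection{Universality}
The same formula defines $\mathsf Z(Y)$ for every projective surface $Y$ with equivariant line bundles $\mathcal L_j$. By localization, it also defines $\mathsf Z(Y)$ for disjoint unions of copies of $\com^2$ with torus actions. Let $\mathsf Z(\com^2)$ denote the series for tangent weights $(\hbar,-\hbar)$ and $c_1(\mathcal L_j)=a_j$.

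\begin{Lemma}\label{univ}
There are power series $H_g(a)$ satisfying
\begin{align*}
\log\mathsf Z(\com^2)&=\sum_{g\geq0}\hbar^{2g-2}H_g(a),\\
\log\mathsf Z(X)&=-\frac12\sum_{j,l}\langle\beta_j,\beta_l\rangle\frac{\partial^2H_0}{\partial a_j\partial a_l}+12H_1.
\end{align*}
\end{Lemma}

\begin{proof}
The induction of \cite[Section 3]{egl} applies to products of Hilbert schemes and is equivariant, see \cite[Section 3.1]{co}. It expresses each coefficient of $\log\mathsf Z(Y)$, in each cohomological degree, as a universal polynomial in the integrals over $Y$ of monomials in $c_1(\mathcal L_j)$, $c_1(Y)$, $c_2(Y)$.

On disjoint unions of copies of $\com^2$, the series $\mathsf Z$ is multiplicative. The monomial integrals over $\com^2$ are linearly independent functions of the weights. So the values of finitely many of them on such unions are Zariski dense. The universal polynomials are thus additive, hence linear:
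$$\log\mathsf Z(Y)=\int_Y\mathsf U\big(c_1(\mathcal L_\bullet),c_1(Y),c_2(Y)\big)$$
for a power series $\mathsf U$. On $\com^2$, the integral is $-\hbar^{-2}\mathsf U(a,0,-\hbar^2)$. On $X$, we have $c_1(X)=0$ and $c_2(X)=12$.
\end{proof}

\section{Vertex operators}\label{three}
\subsection{The leading term}
Set $m=1$, and let the $z_i$ be rational numbers with $0<z_i<1/2\ell$. Let $\hbar\to0$ through the positive values for which $1/\hbar$ and all $z_i/\hbar$ are even integers. We evaluate $\mathsf Z(\com^2)$ at $a=\hbar N$ with $N\in\Z_{\geq0}^J$. Let
$$b_r^i=\sum_{r'>r}N_{(r',i)}.$$

The class $\mathsf W-\mathsf W_\emptyset$ has rank 0, so we may measure weights in units of $\hbar$. Let $\mathsf t=e^\hbar$, so $\eu(\mathsf t^k)=k$ for $k\neq0$. We extend $\eu$ multiplicatively by
$$\eu\Big(\frac{\mathsf t^k}{(1-\mathsf t)(1-\mathsf t^{-1})}\Big)=\frac1{G(k+1)},\qquad k\geq0.$$
The extension is consistent because $G(k+2)G(k)=k\,G(k+1)^2$. It gives $\eu(\mathsf t^{k+1}/(1-\mathsf t))=1/k!$. Define
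$$\mathsf P=p^{\frac12\sum(b_r^i)^2}\eu(\mathsf W_\emptyset)=p^{\frac12\sum(b_r^i)^2}\prod_jG(N_j+1)\prod_\mu G\Big(\frac{\mu(\hbar N)}\hbar+1\Big)^{-n_\mu}.$$

All $\mu(0)$ are positive. We apply the expansion
\begin{multline*}
\log G(k+1)\sim\frac{k^2}2\log k-\frac{3k^2}4+\frac k2\log2\pi-\frac{\log k}{12}\\+\text{(a power series in }k^{-2}).
\end{multline*}
The class $\mathsf W_\emptyset$ vanishes when $N=0$. It also vanishes when $m$ and the $z_i$ are set to 0, so $\sum n_\mu\mu_j\mu_l=\delta_{jl}$. Hence the powers of $\hbar$ match \eqref{genus}, and $\mathsf P$ has a genus expansion. Its data are
\begin{equation}\label{Pdata}
\mathsf k_{jl}=a_j^{\delta_{jl}}\,p^{\,\partial_{N_j}\partial_{N_l}\frac12\sum(b_r^i)^2}\prod_\mu\mu(a)^{-n_\mu\mu_j\mu_l},\qquad e^{12F_1}=\prod_\mu\mu(a)^{n_\mu}.
\end{equation}

\subsection{A trace}
We use the infinite wedge space, with fermions $\psi_y,\psi_y^*$ for $y\in\Z+\frac12$, bosons $\alpha_n$, and energy operator $L_0$, see \cite{ok}. The charge 0 subspace has an orthonormal basis $|\lambda\rangle$ indexed by partitions, or by the Maya diagrams $M_\lambda=\{\lambda_k-k+\frac12\}_{k\geq1}$. Let
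$$V_c(\xi)=\exp\Big(c\sum_{n>0}\frac{\xi^n\alpha_{-n}}n\Big)\exp\Big(-c\sum_{n>0}\frac{\xi^{-n}\alpha_n}n\Big),\qquad V_\pm=V_{\pm1/\hbar}(1).$$
Then $V_-$ is the transpose $V_+^*$.

We identify a set $M$ with the rational function $\sum_{y\in M}\mathsf t^y$, and we write $\overline M(\mathsf t)=M(\mathsf t^{-1})$. Monomial ideals on $\com^2$ satisfy $\chi(I_\lambda,I_{\lambda'})=\overline{M_\lambda}M_{\lambda'}$. Let $h_\lambda$ be the product of the hook lengths, so $\eu(T_\lambda)=(-1)^{|\lambda|}h_\lambda^2$. For our weights, \cite[Theorem 1 and Section 2.3]{co} gives
\begin{equation}\label{CO}
\langle\lambda'|V_+|\lambda\rangle=(-1)^{|\lambda|}\,\frac{\eu\big(\mathsf t^{1/\hbar}(\chi(\oh)-\overline{M_\lambda}M_{\lambda'})\big)}{h_\lambda h_{\lambda'}}.
\end{equation}

For each $i$, let $r_1,\dots,r_b$ be a list in which $r$ occurs $N_{(r,i)}$ times. Define
$$\mathsf O_i=\frac1{\prod_rN_{(r,i)}!}\sum_{y_1,\dots,y_b}p^{-\sum r_\alpha y_\alpha}\ \psi_{y_1+r_1z_i/\hbar}\cdots\psi_{y_b+r_bz_i/\hbar}\ \psi^*_{y_b}\cdots\psi^*_{y_1},$$
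$$\mathsf T=\tr\ \Lambda^{L_0}\,\mathsf O_4^*\,V_-\,\mathsf O_3\,(\Lambda')^{L_0}\,\mathsf O_2^*\,V_+\,\mathsf O_1.$$
The trace is over the charge 0 subspace.

\begin{Lemma}\label{trace}
Each coefficient of $\mathsf T/\mathsf P$ in the variables \eqref{vars} agrees with that of $\mathsf Z(\com^2)|_{a=\hbar N}$ for all sufficiently small $\hbar$.
\end{Lemma}

\begin{proof}
A coefficient of $\mathsf Z(\com^2)$ is a sum over a finite set of fixed points which does not depend on $\hbar$. At a fixed point, $I_r^i$ corresponds to a Maya diagram shifted by $-b_r^i$. Call it $M_r^i$. Expanding at $\mathsf t=0$,
$$\mathsf E_{\mathcal L_j}=\frac{\mathsf t^{N_j}}{(1-\mathsf t)(1-\mathsf t^{-1})}+\sum_{y\in M_{r-1}^i}\ \sum_{y'\notin M_r^i}\mathsf t^{y'-y},\qquad j=(r,i).$$
The weight 0 occurs $|M_{r-1}^i\setminus M_r^i|$ times. So only the fixed points with $M_0^i\subset\cdots\subset M_\ell^i$ contribute. Then $D_r^i$ is a set of $N_{(r,i)}$ elements for $r\geq1$, and
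$$\sum_r\Big(\tfrac12(b_r^i)^2+d_r^i-d_\ell^i\Big)=-\sum_{r\geq1}\sum_{y\in D_r^i}ry.$$
These nested sets also index the terms of $\mathsf T$, with the same powers of $p$, $\Lambda$, $\Lambda'$.

Let $M_\ell^i=M_\lambda$. Shift each $y\in D_r^i$ to $y+rz_i/\hbar$. For small $\hbar$ there are no collisions, and we obtain the diagram of a partition $\lambda^i$. The class $\mathsf S^i$ equals the class of $I_{\lambda^i}$. The corresponding term of $\mathsf O_i$ takes $|\lambda\rangle$ to $\pm|\lambda^i\rangle$, with the sign of the reordering. For large $L$, the hook formula is
$$\frac1{h_\lambda}=\frac{\prod_{y>y'}(y-y')}{\prod_y(y+L-\frac12)!},$$
where $y,y'$ run over the elements of $M_\lambda$ greater than $-L$. It yields
$$\eu\Big(\sum_{r<r'}(\mathsf t^{(r'-r)z_i/\hbar}-1)\,\overline{D_r^i}\,D_{r'}^i\Big)=\pm\frac{h_\lambda}{h_{\lambda^i}}$$
with the same sign.

In $(-1)^{d+d'}\eu(\mathsf W)$, the four numerators $h_\lambda$ and the factor $(-1)^{d+d'}$ cancel the Euler classes of the tangent spaces at $I$ and $I'$. Since the $z_i/\hbar$ are even, so is $|\lambda^1|+|\lambda^4|$. By \eqref{CO}, what remains is
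$$\langle\lambda^4|V_-|\lambda^3\rangle\,\langle\lambda^2|V_+|\lambda^1\rangle$$
times the four reordering signs. This is the corresponding term of $\mathsf T$.
\end{proof}

\subsection{Asymptotics}
Let $\psi(\xi)=\sum\xi^y\psi_y$ and $\psi^*(\xi)=\sum\xi^{-y}\psi_y^*$. By the boson-fermion correspondence, these are $V_1(\xi)$ and $V_{-1}(\xi)$ up to a shift of charge and a power of $\xi$. Each sum over $y_\alpha$ in $\mathsf O_i$ is a contour integral,
$$\sum_yp^{-ry}\,\psi_{y+rz_i/\hbar}\otimes\psi_y^*=\oint\frac{d\xi}{2\pi\ii\,\xi}\ \xi^{-rz_i/\hbar}\ \psi(\xi)\otimes\psi^*(p^r\xi).$$
Move $(\Lambda')^{L_0}$ to the left in $\mathsf T$, and set $q=\Lambda\Lambda'$. Then $V_+$ and $V_-$ sit at $1$ and $1/\Lambda'$. The two fermions of each pair sit at points $e^{w^+}$ and $e^{w^-}$ with
\begin{equation}\label{pair}
w^+-w^-=-r\log p=\ii ru.
\end{equation}

Suppose $\sum c_k=0$ and $|\xi_1|<\cdots<|\xi_n|<|\xi_1/q|$. The Heisenberg relations give the standard formula
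\begin{equation}\label{heis}
\tr\ q^{L_0}V_{c_n}(\xi_n)\cdots V_{c_1}(\xi_1)=\frac1{(q)_\infty}\prod_{k<l}\vartheta(\xi_k/\xi_l)^{c_kc_l},
\end{equation}
where $\vartheta(e^{-w})=e^{-w/2}\Theta(w)$. Between fermions, the powers of $\xi$ convert $\vartheta$ into $\Theta$, as in the Cauchy determinant. Hence, up to a negligible factor,
\begin{equation}\label{cint}
\mathsf T=\frac1{(q)_\infty\prod N_j!}\oint\prod_\alpha e^{\widetilde W_{j(\alpha)}(w_\alpha^+)/\hbar}dw_\alpha^+\prod_{\alpha<\gamma}\frac{\Theta(w_\alpha^+-w_\gamma^+)\Theta(w_\alpha^--w_\gamma^-)}{\Theta(w_\alpha^+-w_\gamma^-)\Theta(w_\alpha^--w_\gamma^+)}.
\end{equation}
The potential for $j=(r,i)$ is determined by
\begin{equation}\label{pot}
\begin{gathered}
\widetilde W_j'(w^+)=x_0(w^+)-x_0(w^-)+(-1)^irz_i,\\
x_0(w)=\zeta(w)-\zeta(w+\log\Lambda').
\end{gathered}
\end{equation}

For $i=1,2,3,4$, we use the integration variables
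$$\xi=e^{w^+},\qquad e^{-w^-},\qquad\Lambda'e^{w^+},\qquad e^{-w^-}/\Lambda'$$
respectively. The contours are circles in $0<|\xi|<1$, and their radii may be fixed arbitrarily once the variables \eqref{vars} are small. By \eqref{heis}, the integrand of $p^{-\frac12\sum(b_r^i)^2}\mathsf T$ is then holomorphic in the variables \eqref{vars} near the origin. At the origin, the factor depending on $\hbar$ is, for each pair,
$$\big(\xi^{-rz_i}(1-\xi)^{\pm1}\big)^{1/\hbar},$$
with the upper sign for $i=1,4$. Its critical point is
$$\xi=\frac{rz_i}{rz_i\mp1}.$$
The critical point lies in the unit disk. It is the unique maximum of the absolute value on the circle through it, and the maximum is nondegenerate.

These properties persist on a small polydisk in the variables \eqref{vars}. Let $w_j^\pm$ be the pair determined by the critical point of type $j$.

\begin{Proposition}\label{term}
As series in the variables \eqref{vars},
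$$\mathsf C(J,\beta_\bullet)=(q)_\infty^{-12}\ \mathsf R(x_0,w_\bullet^\pm;\beta_\bullet).$$
\end{Proposition}

\begin{proof}
Take the circles through the critical points and apply Laplace's method to \eqref{cint}. The expansion at the critical points is the integral of Section \ref{integral}. So $\mathsf T$ has the genus expansion of $\mathcal M/(q)_\infty$, whose residue is the right side.

For fixed $i$, the critical points for different $r$ are distinct at the origin. So the leading coefficient of the expansion of $p^{-\frac12\sum(b_r^i)^2}\mathsf T$ does not vanish on the polydisk. Hence $\log(\mathsf T/\mathsf P)$ has an asymptotic expansion which is uniform there. By Cauchy's formula, we may pass to Taylor coefficients.

By Lemmas \ref{trace} and \ref{univ}, the expansion of $\log(\mathsf T/\mathsf P)$ is $\sum\hbar^{2g-2}H_g(\hbar N)$. The data of $\mathsf T$ are therefore obtained from \eqref{Pdata} by multiplying $\mathsf k_{jl}$ by $\exp(\partial_{a_j}\partial_{a_l}H_0)$ and $e^{12F_1}$ by $e^{12H_1}$. By the second formula of Lemma \ref{univ}, the residue \eqref{R} of these data is \eqref{cont}.
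\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{end}
The coefficients on both sides of Proposition \ref{term} are rational functions of the $z_i$, regular at the generic point of the line \eqref{weights}. On the right side, this follows from property (a) and the implicit function theorem for the critical points. So we may specialize to \eqref{weights}.

By \eqref{pot}, the critical points of types $(r,1),\dots,(r,4)$ then all satisfy
\begin{equation}\label{crit}
x_0(w^+)-x_0(w^++r\log p)=rz.
\end{equation}
They are distinct on $C_q$, and the left side has degree 4. So they are all the solutions. By \eqref{loc}, $Z_\beta(z)$ is the expansion of
$$\Phi(z)=(q)_\infty^{-12}\sum_{J,\,\beta_\bullet}2^{|J|}\,\mathsf R(x_0,w_\bullet^\pm;\beta_\bullet).$$
Here $J$ runs over finite sets of pairs $(r,w^+)$ satisfying \eqref{crit}, and $\sum r_j\beta_j=\beta$.

We now set $z=0$. Let $\mathbb O$ be the ring of convergent series in the variables \eqref{vars}, and let $\mathbb K$ be its fraction field. The Tate curve $C_q$, the point $p$, and the function $x_0$ are defined over $\mathbb K$. By property (a) and \eqref{pair}, $\mathsf R$ is a rational function of the points $w_j^+$ defined over $\mathbb K$. The sum $\Phi$ is symmetric in the solutions of each equation \eqref{crit}. Hence $\Phi\in\mathbb K(z)$.

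Let $c=-\frac12\log\Lambda'$. After a translation of $w$, the function $x_0$ becomes
$$x_0(w)=\zeta(w+c)-\zeta(w-c),$$
which is even of degree 2. So the solutions of \eqref{crit} at $z=0$ are the four pairs
$$w^\pm=e\pm\frac{\ii ru}2,\qquad e\in C_q[2].$$
These are simple solutions and satisfy the hypotheses of Section \ref{integral}. Therefore $\Phi$ is regular at $z=0$, and $\Phi(0)$ is the sum over the points \eqref{nodes}.

Write $\Phi=\Phi_1/\Phi_2$ with $\Phi_1,\Phi_2\in\mathbb O[z]$ and $\Phi_2(0)\neq0$. The coefficients of $Z_\beta(z)$ are regular at $z=0$. So we may set $z=0$ in the identity $\Phi_2Z_\beta=\Phi_1$, and we obtain
$$Z_\beta(0)=\Phi(0).$$

By Proposition \ref{glue}, the left side is the coefficient of $v^\beta$ in $Z$. For fixed $p$ and $q$, it is independent of $c$. The right side is meromorphic in $c\in\com$, so it is constant. By property (b), we may replace $x_0$ by $-x_0/2c$, which tends to $\mathsf x$ as $c\to0$. The coefficient of $v^\beta$ in $Z$ is thus
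\begin{equation}\label{final}
(q)_\infty^{-12}\sum_{J,\,\beta_\bullet}2^{|J|}\,\mathsf R(\mathsf x,w_\bullet^\pm;\beta_\bullet),\qquad J\subset\Z_{>0}\times C_q[2].
\end{equation}

By property (a) and the product formula for $\Theta$, each term has a Laurent expansion in $q^{1/2}$ with coefficients rational in $p^{1/2}$. The equality, proven for small $p$, is therefore an equality of rational functions in each degree in $q$. In particular, it holds for $p=e^{-\ii u}$ with $u$ small. Proposition \ref{solve} identifies \eqref{final} with the formula of Theorem \ref{main}. \qed

\section{Classes of square 2}\label{ex}
Let $\beta\in\mathcal P$ have square 2. Then $\beta=f_1+f_2$ with $f_1,f_2$ isotropic and $\langle f_1,f_2\rangle=1$. There is no other nontrivial decomposition of $\beta$ in $\mathcal P$. We write $\Theta$ and $\wp$ for the values at $\ii u$.

There are four sets $J=\{(1,e)\}$. For each, with $\wp_+=\wp(w^+)$ and $c=2\wp'(w^+)$,
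$$W(s)=\frac c2(s^2+\wp_+s^4+\cdots),\qquad K(s)=-\frac{s^2}{\Theta^2}(1+\wp s^2+\cdots).$$
Wick's formula gives
$$F_0=(\wp_+-\wp)\frac{a^3}c+\cdots,\qquad F_1=\Big(\frac{\wp_+}2+\wp\Big)\frac ac+\cdots.$$
The residue is $\Theta^2\big(6\wp_++12\wp-6(\wp_+-\wp)\big)=18\,\Theta^2\wp$. These sets contribute $144\,\Theta^2\wp$ in total.

If $f_1$ and $f_2$ are placed at distinct points $e,e'\in C_q[2]$, the residue is
$$\kappa_{12}^{-1}=\Theta^2\big(\wp-\wp(e-e')\big).$$
The sum over the 12 ordered pairs, with weight $2^2$, is $48\,\Theta^2\wp$. Finally, $v^{f_1}$ and $v^{f_2}$ each have coefficient 8 in $(q)_\infty^{12}Z$. Taking the logarithm gives the following evaluation.

\begin{Corollary}
For $\beta\in\mathcal P$ with $\langle\beta,\beta\rangle=2$,
$$\sum_{g,d}N_{g,(\beta,d)}\,u^{2g-2}q^d=192\,\Theta(\ii u)^2\wp(\ii u)-64.$$
\end{Corollary}

At $q=0$, the right side is $16(p+6+p^{-1})$, in agreement with the Klemm-Mari\~no formula \cite{km,ob}. In particular, $N_{1,(\beta,0)}=128$. For $d>0$, the coefficient of $u^2q^d$ is
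$$384\,\sigma_1(d)=\sigma_1(d)\,(128\cdot2+2\cdot8\cdot8),$$
in agreement with \eqref{mp2}.

\begin{thebibliography}{99}
\bibitem{bf} K. Behrend and B. Fantechi, {\em Symmetric obstruction theories and Hilbert schemes of points on threefolds}, Algebra Number Theory {\bf 2} (2008).
\bibitem{beo} G. Borot, B. Eynard, and N. Orantin, {\em Abstract loop equations, topological recursion and new applications}, Commun. Number Theory Phys. {\bf 9} (2015).
\bibitem{br} T. Bridgeland, {\em Hall algebras and curve-counting invariants}, J. Amer. Math. Soc. {\bf 24} (2011).
\bibitem{co} E. Carlsson and A. Okounkov, {\em Exts and vertex operators}, Duke Math. J. {\bf 161} (2012), arXiv:0801.2565.
\bibitem{ch} L. Chekhov, {\em Genus one correction to multi-cut matrix model solutions}, Theoret. Math. Phys. {\bf 141} (2004).
\bibitem{dv} R. Dijkgraaf and C. Vafa, {\em Toda theories, matrix models, topological strings, and $N=2$ gauge systems}, arXiv:0909.2453.
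\bibitem{egl} G. Ellingsrud, L. G\"ottsche, and M. Lehn, {\em On the cobordism class of the Hilbert scheme of a surface}, J. Algebraic Geom. {\bf 10} (2001).
\bibitem{ekk} B. Eynard, A. Kokotov, and D. Korotkin, {\em Genus one contribution to free energy in hermitian two-matrix model}, hep-th/0403072.
\bibitem{eo} B. Eynard and N. Orantin, {\em Invariants of algebraic curves and topological expansion}, Commun. Number Theory Phys. {\bf 1} (2007).
\bibitem{fay} J. Fay, {\em Theta functions on Riemann surfaces}, Lecture Notes in Math. {\bf 352}, Springer, 1973.
\bibitem{gsy} A. Gholampour, A. Sheshmani, and S.-T. Yau, {\em Nested Hilbert schemes on surfaces: virtual fundamental class}, Adv. Math. {\bf 365} (2020).
\bibitem{gt} A. Gholampour and R. P. Thomas, {\em Degeneracy loci, virtual cycles and nested Hilbert schemes II}, Compos. Math. {\bf 156} (2020), arXiv:1902.04128.
\bibitem{gny} L. G\"ottsche, H. Nakajima, and K. Yoshioka, {\em Instanton counting and Donaldson invariants}, J. Differential Geom. {\bf 80} (2008).
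\bibitem{gp} T. Graber and R. Pandharipande, {\em Localization of virtual classes}, Invent. Math. {\bf 135} (1999).
\bibitem{gkmw} T. Grimm, A. Klemm, M. Mari\~no, and M. Weiss, {\em Direct integration of the topological string}, hep-th/0702187.
\bibitem{km} A. Klemm and M. Mari\~no, {\em Counting BPS states on the Enriques Calabi-Yau}, Comm. Math. Phys. {\bf 280} (2008).
\bibitem{la} T. Laarakker, {\em Monopole contributions to refined Vafa-Witten invariants}, Geom. Topol. {\bf 24} (2020).
\bibitem{lw} J. Li and B. Wu, {\em Good degeneration of Quot-schemes and coherent systems}, Comm. Anal. Geom. {\bf 23} (2015).
\bibitem{lqw} W.-P. Li, Z. Qin, and W. Wang, {\em Vertex algebras and the cohomology ring structure of Hilbert schemes of points on surfaces}, Math. Ann. {\bf 324} (2002).
\bibitem{ma} E. Markman, {\em Generators of the cohomology ring of moduli spaces of sheaves on symplectic surfaces}, J. Reine Angew. Math. {\bf 544} (2002).
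\bibitem{mnop} D. Maulik, N. Nekrasov, A. Okounkov, and R. Pandharipande, {\em Gromov-Witten theory and Donaldson-Thomas theory I, II}, Compos. Math. {\bf 142} (2006).
\bibitem{mp} D. Maulik and R. Pandharipande, {\em New calculations in Gromov-Witten theory}, Pure Appl. Math. Q. {\bf 4} (2008), math/0601395.
\bibitem{no} N. Nekrasov and A. Okounkov, {\em Seiberg-Witten theory and random partitions}, in The unity of mathematics, Birkh\"auser, 2006.
\bibitem{ob} G. Oberdieck, {\em Curve counting on the Enriques surface and the Klemm-Mari\~no formula}, arXiv:2305.11115.
\bibitem{ow} G. Oberdieck and B. Williams, {\em Quasi-modular forms for the orthogonal group and Gromov-Witten theory of Enriques surfaces}, arXiv:2505.09535.
\bibitem{ok} A. Okounkov, {\em Infinite wedge and random partitions}, Selecta Math. {\bf 7} (2001).
\bibitem{pp} R. Pandharipande and A. Pixton, {\em Gromov-Witten/Pairs correspondence for the quintic 3-fold}, J. Amer. Math. Soc. {\bf 30} (2017).
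\bibitem{pa} J. Pardon, {\em Universally counting curves in Calabi-Yau threefolds}, arXiv:2308.02948.
\bibitem{si} B. Siebert, {\em Virtual fundamental classes, global normal cones and Fulton's canonical classes}, in Frobenius manifolds, Vieweg, 2004.
\end{thebibliography}

\end{document}
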